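\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[1]{{\it Step #1}}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\OOO}{\mathcal O}
\newcommand{\KKK}{\mathcal K}
\newcommand{\OG}{\mathrm O}
\newcommand{\Ow}{\mathrm O_{\mathrm{div}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
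\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Automorphism groups over finite fields]
{A Torelli-type theorem for automorphism groups of projective varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective variety over a finite field.
We prove that, up to finite index,
every symmetry of the N\'eron--Severi lattice of $X$ that preserves the nef cone,
the intersection form and the canonical degree is induced by an automorphism of $X$.
We prove a corresponding theorem for pseudo-automorphisms and the volume function on the divisor class group.
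There is no assumption on the dimension, the Kodaira dimension or the characteristic,
and none on the singularities beyond normality.
We then give an algorithm that passes from generators of the group of lattice symmetries
to generators of the automorphism group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $X$ be a normal projective variety of dimension $n\ge 2$ over a field $k$,
and let $S_X$ be the lattice of Cartier divisors on $X$ modulo numerical equivalence.
The group $\Aut(X)$ of automorphisms defined over $k$ acts on $S_X$ from the right by pull-back,
which gives a homomorphism
$$
\varphi_X\colon \Aut(X)\to \GL(S_X).
$$
This action preserves the \emph{numerical data} of $X$,
by which we mean the nef cone $\Nef(X)\subset S_X\otimes\R$ and the two forms
$$
x\mapsto x^n \quad\textrm{and}\quad x\mapsto K_X\cdot x^{n-1}.
$$
Let $\OG(X)\subset \GL(S_X)$ be the group of \emph{all} automorphisms of $S_X$ that preserve these data.

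For a complex $K3$ surface,
the Torelli theorem of Piatetski-Shapiro and Shafarevich~\cite{PSS} implies that
$\varphi_X$ has finite kernel and that its image has finite index in $\OG(X)$.
This fact makes $\Aut(X)$ accessible to lattice theory.
It underlies both the finite generation theorem of Sterk~\cite{Sterk}
and the algorithm of Shimada~\cite{Shimada}.
For a general variety there is no period map with comparable properties,
and symmetries of the lattice need not come from automorphisms.

We show that, over a finite field,
this consequence of the Torelli theorem holds for every normal projective variety.

\begin{theorem}\label{thm:main}
Let $X$ be a normal projective variety of dimension $n$ over a field $k$.
\begin{itemize}
\item[(1)] If $k$ is finite, then $\Ker\varphi_X$ is finite and $\Image\varphi_X$ has finite index in $\OG(X)$.
\item[(2)] If $k$ is finite, then, up to isomorphism,
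only finitely many normal projective varieties of dimension $n$ over $k$
have numerical data isomorphic to those of $X$.
\item[(3)] If $k=\Fpbar$, then $\Image\varphi_X$ has finite index in $\OG(X)$.
\end{itemize}
\end{theorem}

The fields $\Fpbar$ are the only algebraically closed fields for which (3) is true
(Proposition~\ref{prop:sharp}).

Our second theorem concerns birational maps.
A birational map is \emph{small} if it is an isomorphism in codimension one.
The small birational self-maps of $X$ form the group $\PsAut(X)$ of \emph{pseudo-automorphisms}.
When $X$ is smooth and $K_X$ is nef, this is the group of all birational self-maps.
It acts on the Weil divisor class group $\Cl(X)$
and preserves the \emph{divisorial data} of $X$, namely
\begin{itemize}
\item[(i)] the canonical class $K_X\in\Cl(X)$,
\item[(ii)] the volume function $\vol\colon \Cl(X)\to\R$, and
\item[(iii)] the set of classes $D$ such that $|D|$ defines a birational map.
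\end{itemize}
Let $\Ow(X)$ be the group of all automorphisms of $\Cl(X)$ that preserve these data.

\begin{theorem}\label{thm:bir}
Let $X$ be a normal projective variety of dimension $n$ over a finite field $k$.
\begin{itemize}
\item[(1)] The homomorphism $\PsAut(X)\to\Ow(X)$ has finite kernel, and its image has finite index.
\item[(2)] Up to small birational maps,
only finitely many normal projective varieties of dimension $n$ over $k$
have divisorial data isomorphic to those of $X$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:criterion} refines (1).
It determines exactly which groups preserving only (i) and (ii)
are induced, up to finite index, by pseudo-automorphisms.
The proofs use neither resolution of singularities nor the minimal model program,
and the section rings that occur are not assumed to be finitely generated.

\begin{example}
Let $X$ be a $K3$ surface over $\Fpbar$.
Then $\OG(X)$ is the stabilizer of the nef chamber in the orthogonal group of $S_X$,
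the group studied in~\cite{Shimada}.
Theorem~\ref{thm:main} shows that $\Image\varphi_X$ has finite index in this group.
The argument is the same for every $p$ and every height,
and it involves no periods and no lifting to characteristic $0$.
\end{example}

\begin{example}
Suppose that $k$ is finite and that every $x\in\Nef(X)$ with $x^n>0$ is ample.
Then $\Image\varphi_X$ is an arithmetic group and $\Aut(X)$ is finitely presented
(Corollary~\ref{cor:arith}).
If moreover the form $K_X\cdot x^{n-1}$ vanishes and $x^n$ is proportional to a power of a rational quadratic form of signature $(1,\rho-1)$,
where $\rho=\rank S_X\ge 3$,
then $\Image\varphi_X$ is a lattice in $\OG(1,\rho-1)$.
Thus intersection numbers and the ample cone alone can force $\Aut(X)$ to be large.
\end{example}

We do not prove that $\Aut(X)$ is finitely generated for every $X$ over a finite field.
Theorem~\ref{thm:main} shows that this problem is equivalent to the same problem for $\OG(X)$.
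Our proofs also give no explicit bound for the indices.

\subsection{Comparison with earlier work}
For $K3$ surfaces in odd characteristic,
the finiteness of the index is due to Lieblich and Maulik~\cite{LieblichMaulik},
who use lifting and the crystalline Torelli theorem of Ogus.
Bright, Logan and van Luijk~\cite{BLvL} extended it to non-closed fields.
Brandhorst, Martin and Schnieders~\cite{BMS} proved the cone conjecture for Enriques surfaces in all characteristics
by means of double covers, without a Torelli theorem.
For rational surfaces with large automorphism groups,
see Harbourne~\cite{Harbourne} and Cantat and Dolgachev~\cite{CD}.
Each of these results rests on the geometry of a special class of surfaces.

In general, discrete automorphism groups need not be finitely generated
(Lesieutre~\cite{Lesieutre}), even for rational surfaces (Dinh, Oguiso, Yu and Zhou~\cite{DOYZ}).
Oguiso~\cite{Oguiso} found that the field $\Fpbar$ is exceptional in this respect
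for surfaces birational to $K3$ surfaces in odd characteristic.

We construct automorphisms by the pigeonhole principle,
as Tate~\cite{Tate} constructed endomorphisms of abelian varieties.
The difficulty lies in the finiteness theorem to which the principle is applied.
For Theorem~\ref{thm:main} we need a substitute for Matsusaka's big theorem,
which was proved for smooth varieties in characteristic $0$ in~\cite{Matsusaka}
and for surfaces in all characteristics in~\cite{MM},~\cite{Kollar85}.
For Theorem~\ref{thm:bir}, a statement about ample divisors would not suffice,
because the image of an ample class under $\Ow(X)$ is not known in advance to be ample on any model.
Our main technical result, Theorem~\ref{thm:finite},
is a finiteness theorem for varieties with a big Weil divisor, and it covers both cases.

Several ingredients of its proof are borrowed.
Passing to a limit of birational models of a fixed function field
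is a device of Hacon, McKernan and Xu~\cite{HMX}.
The use of the Cartier operator in place of vanishing theorems follows~\cite{Keeler} and~\cite{MS}.
Lemma~\ref{lem:limit} adapts Zariski's procedure for extracting a divisorial valuation
(see~\cite[Lemma 2.45]{KollarMori}).
In Section~\ref{sec:ample} we count sections by Okounkov's method~\cite{LM}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects basic facts on volumes of Weil divisors.
In Section~\ref{sec:frob} we bound the dimension of a space of sections from below by a volume.
In Section~\ref{sec:finite} we introduce weak polarizations and prove the finiteness theorem,
and in Section~\ref{sec:ample} we apply it to ample divisors.
Theorems~\ref{thm:main} and~\ref{thm:bir} are proved in Section~\ref{sec:aut}.
Section~\ref{sec:algo} contains the algorithm and some applications,
and Section~\ref{sec:examples} shows the role of the hypotheses by two examples.

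\section{Preliminaries on divisors and volumes}\label{sec:prelim}
Unless otherwise stated, $k$ is a finite field of characteristic $p$,
and varieties are geometrically integral.
Let $Y$ be a normal projective variety of dimension $n$ over $k$.
A \emph{divisor} is an integral Weil divisor.
We often use the same letter for a divisor and its class.
We regard
$$
H^0(Y,D):=\{f\in k(Y)^\times \mid \dv(f)+D\ge 0\}\cup\{0\}
$$
as a subspace of $k(Y)$, and write $h^0(D)$ for its dimension.
The \emph{volume} of $D$ is
$$
\vol(D):=\lim_{m\to\infty} n!\,h^0(mD)/m^n.
$$
The limit exists by~\cite[Theorem 3.5]{FKL}, and hence $\vol(mD)=m^n\vol(D)$ for $m\ge 1$.
We call $D$ \emph{big} if $\vol(D)>0$,
and \emph{birational} if $H^0(Y,D)\ne 0$ and the ratios of its elements generate the field $k(Y)$.
The sum of a birational divisor and an effective divisor is birational.

We use two standard finiteness properties.
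\begin{itemize}
\item[{[F1]}] A projective space over $k$ contains only finitely many
reduced equidimensional closed subschemes of degree $\le d$,
since each of them is the zero set of a $k$-linear space of forms of degree $d$.
In particular, $Y$ carries only finitely many effective divisors of bounded degree.
\item[{[F2]}] The divisor class group of a normal variety over $k$, projective or not,
is finitely generated (see~\cite{Kahn}).
\end{itemize}

For a subspace $V\subset k(Y)$, let $V^m$ be the span of the products of $m$ elements of $V$.
Suppose that $0\ne V\subset H^0(Y,D)$, and let $W$ be the closure of the image of the rational map defined by $V$.
Since $W$ lies in no hyperplane,
\begin{equation}\label{eq:mindeg}
\dim V\le \deg W+\dim W.
\end{equation}
The Hilbert function of $W$ is $m\mapsto \dim V^m$, and $V^m\subset H^0(Y,mD)$. Hence
\begin{equation}\label{eq:degvol}
\deg W\le \vol(D)\quad\textrm{if $\dim W=n$}.
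\end{equation}

\begin{lemma}\label{lem:perturb}
For any divisors $D$ and $R$, we have $h^0(mD+R)=h^0(mD)+O(m^{n-1})$.
In particular, every big divisor has a birational multiple.
\end{lemma}
\begin{proof}
It suffices to compare $mD+R$ with $mD+R+E$ for a prime divisor $E$.
Choose Cartier divisors $M\ge D$ and $M'\ge R+E$ such that equality holds in the coefficient of $E$.
(Take a principal divisor with the required coefficient,
and add a multiple of a hypersurface section that contains the other relevant components but not $E$.)
Then $H^0(Y,mD+R+E)/H^0(Y,mD+R)$ embeds into $H^0(E,\OOO_E(mM+M'))$,
whose dimension is $O(m^{n-1})$.
For the last assertion, take $-R$ very ample.
\end{proof}

The next lemma is a form of the Khovanskii--Teissier inequality.
We include a proof because $D$ need not be $\Q$-Cartier.

\begin{lemma}\label{lem:KT}
Let $H$ be an ample Cartier divisor, and let $D$ be a divisor with $D\cdot H^{n-1}\ge 0$. Then
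$$
\vol(D)\le (D\cdot H^{n-1})^n/(H^n)^{n-1}.
$$
\end{lemma}
\begin{proof}
We may work over $\bar k$ and assume that $H$ is very ample.
Put $v:=H^n$ and $u:=(D\cdot H^{n-1})/v$.
It is enough to prove
\begin{equation}\label{eq:upper}
h^0(D)\le v\,(u+n)^n/n!
\end{equation}
and to apply it to the multiples of $D$.
For $n=1$, we have $h^0(D)\le uv+1\le v(u+1)$.
For $n\ge 2$, a general $Y_1\in|H|$ is irreducible and normal,
and it meets the singular locus of $Y$ in a subset of codimension $\ge 2$ in $Y_1$.
So $D$ restricts to a divisor $D_1$ on $Y_1$ of the same degree.
Since $h^0(D-jH)=0$ for $j>u$, induction gives
$$
h^0(D)\le \sum_{j=0}^{\lfloor u\rfloor} h^0(Y_1,D_1-jH)
\le v\sum_{j=0}^{\lfloor u\rfloor}\frac{(u-j+n-1)^{n-1}}{(n-1)!}
\le v\int_0^{u+n}\frac{t^{n-1}\,dt}{(n-1)!},
$$
which is~\eqref{eq:upper}.
\end{proof}

\section{Sections produced by the Frobenius map}\label{sec:frob}
Let $L$ be an effective birational divisor on $Y$.
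The space $H^0(Y,L)$ contains $1$ and generates $k(Y)$.
Since $k$ is perfect, we can choose $x_1,\dots,x_n\in H^0(Y,L)$
that form a separating transcendence basis of $k(Y)$.
We put
\begin{equation}\label{eq:R}
\omega:=dx_1\wedge\dots\wedge dx_n,\qquad R:=\dv(\omega)+(n+1)L.
\end{equation}
The class of $R$ is $K_Y+(n+1)L$, and $R$ is effective.
Indeed, at the generic point of a prime divisor, write $x_j=u_j/u_0$,
where $u_0$ is a local equation of $L$ and the $u_j$ are regular. Then
$$
u_0^{n+1}\omega=\sum_{j=0}^n(-1)^j u_j\,du_0\wedge\dots\wedge\widehat{du_j}\wedge\dots\wedge du_n
$$
is regular.

\begin{proposition}\label{prop:frob}
Every divisor $D$ on $Y$ satisfies $h^0(D+R)\ge \vol(D)/n!$.
\end{proposition}
\begin{proof}
Let $q=p^e$. Each $f\in k(Y)$ has a unique expansion
$$
f=\sum_{a} f_a^{\,q}\,x^a,\qquad f_a\in k(Y),
$$
where $a$ runs through $\{0,\dots,q-1\}^n$.
Let $C$ be the Cartier operator on rational $n$-forms.
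It is additive, it satisfies $C(g^p\eta)=g\,C(\eta)$,
and it preserves regularity at smooth points.
For $b\in\{0,\dots,2q-2\}^n$, the form $C^e(x^b\omega)$ equals $\omega$ if $b=(q-1,\dots,q-1)$,
and is zero otherwise.
With $a^*:=(q-1,\dots,q-1)-a$, we therefore have
$$
C^e(x^{a^*}f\omega)=f_a\,\omega.
$$
Suppose that $0\ne f\in H^0(Y,qD)$. Then
$$
\dv(x^{a^*}f\omega)\ge -n(q-1)L-qD-(n+1)L\ge -q\,\bigl(D+(n+1)L\bigr).
$$
As $Y$ is smooth in codimension one,
it follows that $\dv(f_a\omega)\ge -D-(n+1)L$ whenever $f_a\neq 0$;
that is, $f_a\in H^0(Y,D+R)$.
The map $f\mapsto (f_a)_a$ is injective.
Counting elements, we obtain $h^0(qD)\le q^n\,h^0(D+R)$.
Now let $e\to\infty$.
\end{proof}

\begin{corollary}\label{cor:bigfinite}
Let $H$ be an ample Cartier divisor on $Y$.
For each $d$, only finitely many big classes $D\in\Cl(Y)$ satisfy $D\cdot H^{n-1}\le d$.
\end{corollary}
\begin{proof}
Fix $L$ and $R$ as above.
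For such a class $D$, the class $D+R$ is effective and has bounded degree, so [F1] applies.
\end{proof}

\section{Weak polarizations}\label{sec:finite}
We isolate the properties of an ample class that are visible from the volume function.

\begin{definition}
A \emph{weak polarization} of $Y$ is a pair $(L,\delta)$,
consisting of a class $L\in\Cl(Y)$ and a homomorphism $\delta\colon\Cl(Y)\to\Z$,
with the following properties.
\begin{itemize}
\item[{[P1]}] We have $\delta(E)\ge 1$ for every prime divisor $E$.
\item[{[P2]}] The integer $v:=\delta(L)$ is positive and equal to $\vol(L)$.
\item[{[P3]}] We have $\vol(D)\le \delta(D)^n/v^{n-1}$ whenever $\delta(D)\ge 0$.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:KT}, an ample Cartier class $L$ together with $\delta(D):=D\cdot L^{n-1}$
is a weak polarization.
This section is devoted to the following theorem.

\begin{theorem}\label{thm:finite}
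Fix a finite field $k$ and integers $n\ge 2$, $v$ and $c$.
Consider the normal projective varieties $Y$ of dimension $n$ over $k$
with a weak polarization $(L,\delta)$ such that
$$
L\ \textrm{is birational},\qquad \delta(L)=v,\qquad \delta(K_Y)\le c.
$$
Then the pairs $(Y,L)$ fall into finitely many classes under small birational maps that preserve the class $L$.
\end{theorem}

Let $(Y_i,L_i,\delta_i)$, $i=1,2,\dots$, be a sequence of such triples.
We must show that two of the pairs $(Y_i,L_i)$ are equivalent,
and we may pass to subsequences freely.
We first construct limits $B_m$ of spaces of sections,
which have the full volume $v$ by Proposition~\ref{prop:frob}.
We then show that, for a single large $i$, \emph{all} the spaces $B_m$ consist of sections on $Y_i$.
Finally we show that any difference between $Y_i$ and the limit would contradict [P2] or [P3].

\subsection{Passage to a limit}\label{subsec:limit}
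Represent $L_i$ by an effective divisor, and choose a basis of $H^0(Y_i,L_i)$ whose first element is $1$.
By~\eqref{eq:mindeg} and~\eqref{eq:degvol}, this basis maps $Y_i$ birationally
onto a variety of degree $\le v$ in a projective space of dimension $<v+n$.
By [F1], we may assume that this variety does not depend on $i$.
So all the $Y_i$ have the same function field $\KKK$, and
$$
V:=H^0(Y_i,L_i)\subset\KKK
$$
does not depend on $i$.
We identify a prime divisor $E$ on a normal model of $\KKK$ with its valuation $\ord_E$.
Two normal models with the same prime divisors are isomorphic in codimension one.

Fix a separating transcendence basis $x_1,\dots,x_n\in V$,
and define the form $\omega$ and the effective divisor $R_i$ on $Y_i$ by~\eqref{eq:R}.
We have $\delta_i(L_i+R_i)\le c+(n+2)v$.
By [P1], we may therefore assume that
$$
L_i=\sum_{j=1}^s a_jE_{ij},\qquad R_i=\sum_{j=1}^s r_jE_{ij},
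$$
where $E_{i1},\dots,E_{is}$ are distinct prime divisors on $Y_i$,
and where $s$, $a_j$ and $r_j$ are non-negative integers independent of $i$ with $a_j+r_j>0$.
We now take three limits.

\smallskip
{\it Spaces of sections.}
Let $m\ge 1$.
By [P3], the volume of $mL_i+R_i$ is bounded by a number $d_m$ independent of $i$.
If $f\in H^0(Y_i,mL_i+R_i)$, then~\eqref{eq:degvol}, applied to the span of $1,x_1,\dots,x_n,f$,
shows that $x_1,\dots,x_n,f$ satisfy a non-zero polynomial relation over $k$ of degree $\le d_m$.
There are finitely many such polynomials, and each leaves finitely many possibilities for $f\in\KKK$.
By a diagonal argument, we may assume that there are subspaces $B_m\subset\KKK$ with
$$
H^0(Y_i,mL_i+R_i)=B_m\quad\textrm{for all $i\ge m$}.
$$
Proposition~\ref{prop:frob} gives
\begin{equation}\label{eq:dimB}
\dim B_m\ge v\,m^n/n!.
\end{equation}

\smallskip
{\it Valuations.}
If $0\ne f\in V^m$, then $\dv(f)+mL_i$ is an effective divisor on which $\delta_i$ takes the value $mv$.
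Hence $-ma_j\le \ord_{E_{ij}}(f)\le mv$.
Every element of the countable group $\KKK^\times$ is a ratio of two such functions.
By another diagonal argument, we may assume that, for each $f\in\KKK^\times$ and each $j$,
the sequence $\ord_{E_{ij}}(f)$ is eventually constant.
Let $w_j(f)$ be its final value.
Then $w_j\colon\KKK^\times\to\Z$ is a valuation, possibly trivial.

\smallskip
{\it The remaining prime divisors.}
Let $\Lambda$ be the integral closure of $k[x_1,\dots,x_n]$ in $\KKK$, and put $U:=\Spec\Lambda$.
Let $Y_i^\circ$ be the complement of $E_{i1}\cup\dots\cup E_{is}$ in $Y_i$.
At the generic point of a prime divisor $F$ of $Y_i^\circ$,
the functions $x_1,\dots,x_n$ are regular and $\omega$ does not vanish,
so the map $(x_1,\dots,x_n)$ is \'etale there.
Thus the center of $F$ on $\A^n$ has codimension one, and $F$ is a prime divisor of $U$.

Let $T_i$ be the finite set of prime divisors of $U$ that are not prime divisors of $Y_i^\circ$.
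The kernel of $\Z^{T_i}\to\Cl(U)$ consists of divisors of units on $Y_i^\circ$,
and the group of these units modulo $k^\times$ embeds into $\Z^s$.
Hence $|T_i|\le s+\rank\Cl(U)$, and this bound is finite by [F2].
Choose a set $T$ that is maximal among the sets contained in infinitely many $T_i$,
and keep only those indices $i$.
Then $T\subset T_i$ for all $i$, and each prime divisor of $U$ outside $T$
belongs to $T_i$ for only finitely many $i$.

\smallskip
By these definitions, every non-zero $f\in B_m$ satisfies
\begin{equation}\label{eq:Bm}
\begin{cases}
w_j(f)\ge -ma_j-r_j & \textrm{for $j=1,\dots,s$},\\
\ord_F(f)\ge 0 & \textrm{for every prime divisor $F\notin T$ of $U$}.
\end{cases}
\end{equation}
Choose a non-zero $u\in\Lambda$ that vanishes along all members of $T$.
Then $B_m\subset\Lambda[1/u]$ for all $m$.

\subsection{The limit valuations}
A limit of divisorial valuations need not be divisorial or trivial.
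Here the bound on the order of $\omega$ along $E_{ij}$ excludes all other possibilities.

\begin{lemma}\label{lem:limit}
For each $j$, there are a finitely generated smooth $k$-algebra $A_j$ with fraction field $\KKK$
and a non-zero element $t_j\in A_j$ such that $\Lambda[1/u]\subset A_j[1/t_j]$ and one of the following holds.
\begin{itemize}
\item[(a)] The valuation $w_j$ is trivial, $t_j=1$, and $\omega$ generates $\Omega^n_{A_j/k}$.
\item[(b)] The ideal $t_jA_j$ is prime, and $w_j$ is $e_j$ times its valuation for some integer $e_j\ge 1$.
\end{itemize}
\end{lemma}
\begin{proof}
If $w_j$ is trivial, take a localization of $\Lambda[1/u]$ that is \'etale over $k[x_1,\dots,x_n]$.
Suppose that $w_j$ is non-trivial.
Then so is its restriction to $\KKK_0:=k(x_1,\dots,x_n)$.
Put $x_0:=1$, and choose $l\in\{0,\dots,n\}$ such that $w_j(x_l)$ is minimal.
The valuation $w_j$ is non-negative on $C_0:=k[x_0/x_l,\dots,x_n/x_l]$,
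and $\omega_0:=x_l^{-n-1}\omega$ generates $\Omega^n_{C_0/k}$.
Since $\ord_{E_{ij}}(x_l)\ge -a_j$ and $\ord_{E_{ij}}(\omega)=r_j-(n+1)a_j$, we have
$$
\ord_{E_{ij}}(\omega_0)\le r_j\quad\textrm{for all $i$}.
$$

Suppose that we have constructed a finitely generated smooth algebra $C_\nu$
with fraction field $\KKK_0$ on which $w_j\ge 0$,
and a generator $\omega_\nu$ of $\Omega^n_{C_\nu/k}$,
such that $\omega_0=J_\nu\omega_\nu$ with $w_j(J_\nu)\ge\nu$.
For large $i$, the valuations $\ord_{E_{ij}}$ and $w_j$ agree on $J_\nu$ and on a finite set of generators of $C_\nu$.
Then $\omega_\nu$ is regular along $E_{ij}$, and hence
\begin{equation}\label{eq:nu}
\nu\le w_j(J_\nu)\le\ord_{E_{ij}}(\omega_0)\le r_j.
\end{equation}
Let $\mathfrak p\ne 0$ be the center of $w_j$ on $C_\nu$, and suppose that its height $b$ is at least $2$.
After inverting an element outside $\mathfrak p$,
we find \'etale coordinates $y_1,\dots,y_n$ on $C_\nu$ with $\mathfrak p=(y_1,\dots,y_b)$.
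Number them so that $w_j(y_1)\le\dots\le w_j(y_b)$, and put
$$
C_{\nu+1}:=C_\nu[y_2/y_1,\dots,y_b/y_1].
$$
This is a smooth chart of the blow-up of $\mathfrak p$, and $w_j\ge 0$ on it.
Its module of $n$-forms is generated by $\omega_{\nu+1}:=y_1^{1-b}\omega_\nu$,
so $w_j(J_{\nu+1})\ge\nu+1$.

By~\eqref{eq:nu} this process stops, and we reach an algebra $C_\nu$ on which the center of $w_j$ has height one.
The center $\mathfrak q$ of $w_j$ on the integral closure of $C_\nu$ in $\KKK$ then also has height one.
Its local ring is a discrete valuation ring, so it is the valuation ring of $w_j$.
Inverting a suitable element outside $\mathfrak q$,
we make the algebra smooth, make $\mathfrak q$ principal with generator $t_j$,
and arrange that the finitely many generators of $\Lambda[1/u]$ lie in $A_j[1/t_j]$.
\end{proof}

We discard finitely many indices $i$, so that, for all $i$ and $j$,
the valuations $\ord_{E_{ij}}$ and $w_j$ agree on $t_j$ and on a finite set of generators of $A_j$.
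Then $\ord_{E_{ij}}\ge 0$ on $A_j$.
Every non-zero $f\in A_j[1/t_j]$ is a power of $t_j$ times an element $f'\in A_j$ with $w_j(f')=0$.
Hence $\ord_{E_{ij}}(f)\ge w_j(f)$.
Combining this with~\eqref{eq:Bm} and $T\subset T_i$, we obtain
\begin{equation}\label{eq:key}
B_m\subset H^0(Y_i,mL_i+R_i)\quad\textrm{for \emph{all} $i$ and \emph{all} $m$}.
\end{equation}
We can now fix $i$ and let $m$ tend to infinity.
None of the estimates that follow has to be uniform in $i$.

\begin{lemma}\label{lem:center}
For each $j$, case {\rm (b)} of Lemma~\ref{lem:limit} holds,
and $E_{ij}$ is the prime divisor $t_j=0$ of $\Spec A_j$.
In particular, $E_{ij}$ does not depend on $i$.
\end{lemma}
\begin{proof}
We fix $i$ and $j$ and omit them from the notation.
Let $\mathfrak p\ne 0$ be the center of $E$ on $A$.
Suppose first that $\mathfrak p$ has height $\ge 2$.

Put $b_m:=0$ in case (a) and $b_m:=\lfloor (ma+r)/e\rfloor$ in case (b).
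By~\eqref{eq:Bm}, in both cases
\begin{equation}\label{eq:bm}
t^{b_m}B_m\subset A\quad\textrm{and}\quad \ord_E(t^{b_m})\le ma+r.
\end{equation}
Let $Z$ be a normal projective variety that contains $\Spec A$
as the complement of an effective ample Cartier divisor $G$.
Choose a Cartier divisor $M\ge L+R$ on $Y$.
If $\Gamma$ is a component of $G$, and $\mu$ is a local equation of $M$ at the center of $\Gamma$ on $Y$,
then~\eqref{eq:key} gives $\ord_\Gamma(f)\ge -m\ord_\Gamma(\mu)$ for all $f\in B_m$.
After replacing $G$ by a multiple, we therefore have
$$
t^{b_m}B_m\subset H^0(Z,mG)\quad\textrm{for all $m\ge 1$}.
$$

Let $\pi\colon Z'\to Z$ be the blow-up of the closure of $\mathfrak p$,
with exceptional Cartier divisor $\Theta$.
Since $\dim\pi(\Theta)\le n-2$, we have $(\pi^*G)^{n-1}\cdot\Theta=0$.
Hence
$$
\varepsilon(N):=(NG)^n-(N\pi^*G-\Theta)^n
$$
is a polynomial in $N$ of degree $\le n-2$.
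Let $N$ be so large that $N\pi^*G-\Theta$ is ample.
As $l\to\infty$, the subspace
$$
H^0(Z',l(N\pi^*G-\Theta))\subset H^0(Z,lNG)
$$
has codimension $\varepsilon(N)\,l^n/n!+O(l^{n-1})$.
Its elements have order $\ge l$ along $E$,
because the center of $E$ on $Z'$ lies on $\Theta$ and not on $\pi^*G$.
If $f\in B_{lN}$ and $t^{b_{lN}}f$ lies in this subspace,
then $\ord_E(f)\ge l-lNa-r$ by~\eqref{eq:bm},
and so $f\in H^0(Y,l(NL-E)+R)$ by~\eqref{eq:key}.
Now~\eqref{eq:dimB} and Lemma~\ref{lem:perturb} give
$$
\vol(NL-E)\ge vN^n-\varepsilon(N).
$$
On the other hand, [P1] and [P3] give, for large $N$,
$$
\vol(NL-E)\le (Nv-1)^n/v^{n-1}=vN^n-nN^{n-1}+O(N^{n-2}).
$$
This is a contradiction. So $\mathfrak p$ has height one, and $E$ is a prime divisor of $\Spec A$.

In case (a), we then have $\ord_E(\omega)=0$.
Thus $r=(n+1)a$, and $a\ge 1$ because $a+r>0$.
Since $B_m\subset A$, the elements of $B_m$ have no pole along $E$,
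so $B_m\subset H^0(Y,m(L-E)+R)$.
This gives $\vol(L-E)\ge v$, which contradicts [P3] because $0\le\delta(L-E)<v$.
Hence we are in case (b).
There $\ord_E(t)=e>0$, so $\mathfrak p=tA$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
We now write $E_j$ for $E_{ij}$.
The prime divisors of $Y_i$ are $E_1,\dots,E_s$ together with the prime divisors of $U$ outside $T_i$,
and $L_i=\sum a_jE_j$.
It remains to show that $T_i=T$ for large $i$.

We have $\dim V^l\ge\binom{l+n}{n}$.
Applying Lemma~\ref{lem:perturb} on one of the $Y_i$,
we find an integer $l$ and a non-zero $\sigma\in V^l$ with $\ord_{E_j}(\sigma)>-la_j$ for all $j$.
Then
$$
\sigma\in H^0(Y_i,\,lL_i-E_1-\dots-E_s)\quad\textrm{for every $i$}.
$$
Let $i$ be so large that $\ord_F(\sigma)=0$ for all $F\in T_i\setminus T$,
and suppose that $T_i\setminus T$ has an element $F$.
By the approximation theorem for Krull domains,
there is a function $\phi\in\KKK$ with $\ord_F(\phi)=-1$ that has no other pole on $U$.
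Its poles on $Y_i$ lie among the $E_j$.
So, for large $N$, the function $\psi:=\sigma^N\phi$ satisfies
$$
\psi\in H^0(Y_i,NlL_i)\quad\textrm{and}\quad \ord_F(\psi)=-1.
$$

Since $U$ is finite over $\A^n$, we may assume that $x_1,\dots,x_{n-1}$
restrict to algebraically independent functions on $F$.
Let $P_m$ be the space of polynomials of degree $\le m$ in $x_1,\dots,x_{n-1}$.
Its non-zero elements have order $0$ along $F$.
Hence the sum
$$
\psi P_m+\psi^2P_m+\dots+\psi^mP_m
$$
is direct, and each of its non-zero elements has a pole along $F$.
This space has dimension $\ge m^n/(n-1)!$,
and it is contained in $H^0(Y_i,m'L_i)$, where $m':=(Nl+1)m$.
Since $F\notin T$, it meets $B_{m'}$ trivially by~\eqref{eq:Bm}.
From~\eqref{eq:dimB} and~\eqref{eq:key}, we get
$$
h^0(Y_i,m'L_i+R_i)\ge v\,(m')^{n}/n!+m^n/(n-1)!\quad\textrm{for all $m$}.
$$
By Lemma~\ref{lem:perturb}, this means $\vol(L_i)>v$, contrary to [P2].
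Hence $T_i=T$, and Theorem~\ref{thm:finite} is proved.
\qed

\section{Ample divisors}\label{sec:ample}
For ample Cartier divisors, the birationality assumption in Theorem~\ref{thm:finite} can be removed.
We use the following inequality, which holds in every characteristic.

\begin{theorem}[Koll\'ar and Matsusaka~\cite{KM}; see also~\cite{Kollar85}]\label{thm:KM}
For integers $n$, $v$ and $c$, there is a polynomial $Q$ of degree $\le n-1$ with the following property.
If $Y$ is a normal projective variety of dimension $n$ over an algebraically closed field,
and $L$ is an ample Cartier divisor on $Y$ with $L^n=v$ and $K_Y\cdot L^{n-1}=c$, then
$$
|\,h^0(mL)-v\,m^n/n!\,|\le Q(m)\quad\textrm{for all $m\ge 1$}.
$$
\end{theorem}

Consequences of the following kind go back to Matsusaka~\cite{Matsusaka}.
We give a proof for completeness.

\begin{proposition}\label{prop:birational}
There is an integer $m_0\ge1$, depending only on $n$, $v$ and $c$,
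such that $m_0L$ is birational for every pair $(Y,L)$ as in Theorem~\ref{thm:KM}.
\end{proposition}
\begin{proof}
In this proof $k$ is algebraically closed.
Let $0\ne V\subset H^0(Y,mL)$, and let $W$ be the closure of the image of the associated map, of dimension $d$.
Let $\mu\colon Y'\to Y$ be the normalized blow-up of the base ideal,
and write $\mu^*(mL)\sim M+F$, where $M$ is the pull-back of a hyperplane and $F$ is an effective Cartier divisor.
Since $M$ and $\mu^*L$ are nef, we have $M^d\cdot(\mu^*L)^{n-d}\le m^dv$.
The left-hand side is $\deg W$ times the degree of $\mu^*L$ on a general fiber of $Y'\to W$,
and this degree is a positive integer. Therefore
\begin{equation}\label{eq:bezout}
\deg W\le m^dv,\qquad\textrm{and}\qquad [k(Y):k(W)]\,\deg W\le m^nv\quad\textrm{if $d=n$}.
\end{equation}

Let $\KKK_m$ be the field generated by the ratios of elements of $H^0(Y,mL)$.
By Theorem~\ref{thm:KM}, there is an integer $m_1$, depending only on $n$, $v$ and $c$, such that
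\begin{equation}\label{eq:m1}
h^0(mL)\ge \tfrac34\,v\,m^n/n!>m^{n-1}v+n\quad\textrm{for all $m\ge m_1$}.
\end{equation}
By~\eqref{eq:mindeg} and~\eqref{eq:bezout},
the degree $e_m:=[k(Y):\KKK_m]$ is finite and at most $m^nv$ for $m\ge m_1$.
Fix an integer $N$ with $(1+n/N)^n<3/2$.
We have $\KKK_m\subset\KKK_{Nm}$.
We claim that, if $m\ge m_1$ and $\KKK_m=\KKK_{Nm}$, then $e_m=1$.

Choose a smooth point on the image of $Y$ under $|mL|$.
We can choose $D\in|mL|$ so that $H^0(Y,D)$ contains
a regular system of parameters $y_1,\dots,y_n$ at this point.
Both $H^0(Y,D)$ and $H^0(Y,ND)$ contain $1$, so they lie in $\KKK_m$.
The lexicographically smallest exponent in the expansion in $y_1,\dots,y_n$
defines a valuation $\nu\colon\KKK_m^\times\to\Z^n$.
On any finite-dimensional subspace, the number of values of $\nu$ equals the dimension.
Let $\Sigma$ be the set of its values on $H^0(Y,ND)$, and put
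$$
V:=H^0(Y,ND)\cdot H^0(Y,D)^n\subset H^0(Y,(N+n)D).
$$
The ratios of elements of $V$ generate $\KKK_m$.
The values of $\nu$ on $V$ include $\Sigma+\{0,1\}^n$.
Hence its values on $V^l$ include the pairwise disjoint boxes $l\alpha+\{0,\dots,l-1\}^n$, $\alpha\in\Sigma$.
So $\dim V^l\ge |\Sigma|\,l^n$, and the image of the map defined by $V$ has degree $\ge n!\,h^0(NmL)$.
Now~\eqref{eq:bezout} and~\eqref{eq:m1} give
$$
e_m\cdot\tfrac34\,v\,(Nm)^n\le v\,(N+n)^nm^n.
$$
Thus $e_m<2$, which proves the claim.

It follows that the sequence $e_{m_1},e_{Nm_1},e_{N^2m_1},\dots$ decreases strictly until it reaches $1$.
So we can take $m_0:=N^{b}m_1$ with $b:=m_1^nv$.
\end{proof}

\begin{corollary}\label{cor:polarized}
Fix a finite field $k$ and integers $n\ge2$, $v$ and $c$.
Up to isomorphism, there are only finitely many pairs $(Y,L)$,
where $Y$ is a normal projective variety of dimension $n$ over $k$
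and $L\in\Pic(Y)$ is ample with $L^n=v$ and $K_Y\cdot L^{n-1}=c$.
\end{corollary}
\begin{proof}
Birationality can be tested over $\bar k$.
So Theorem~\ref{thm:finite} applies to the pairs $(Y,m_0L)$.
A small birational map that matches two ample classes identifies their section rings,
and hence is an isomorphism.
Finally, $m_0L$ determines $L$ up to torsion in $\Cl(Y)$, and this torsion subgroup is finite by [F2].
\end{proof}

\section{Automorphisms and pseudo-automorphisms}\label{sec:aut}
We use the following elementary fact.
Let $G$ be a group acting on a set from the right, let $G'\subset G$ be a subgroup, and let $h$ be a point.
\begin{equation}\label{eq:index}
\parbox{0.82\textwidth}{If the stabilizer $G_h$ is finite,
and the orbit $h^G$ is a finite union of $G'$-orbits, then $G'$ has finite index in $G$.}
\end{equation}
Indeed, $G$ is then a finite union of double cosets $G_h\,g\,G'$.

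\subsection{Proof of Theorem~\ref{thm:main}}
Suppose that $k$ is finite, and let $h\in S_X$ be the class of a very ample divisor.
An isomorphism of numerical data $g\colon S_X\to S_Y$ maps $h$ into the interior of $\Nef(Y)$.
By Kleiman's criterion, $h^g$ is the class of an ample line bundle $L_g$, and
$$
L_g^n=h^n,\qquad K_Y\cdot L_g^{n-1}=K_X\cdot h^{n-1}.
$$
By Corollary~\ref{cor:polarized}, the pairs $(Y,L_g)$ form finitely many isomorphism classes.
This proves (2).

Taking $Y=X$, we see that the orbit of $h$ under $\OG(X)$ is a finite union of orbits of $\Image\varphi_X$.
The stabilizer of $h$ in $\OG(X)$ preserves the lattice $S_X$ and the set $\Nef(X)\cap(2h-\Nef(X))$,
which is compact and has non-empty interior.
So this stabilizer is finite, and $\Image\varphi_X$ has finite index by~\eqref{eq:index}.
The graph of an element of $\Ker\varphi_X$ has degree $(2h)^n$ in the Segre embedding of $X\times X$,
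so $\Ker\varphi_X$ is finite by [F1].
This proves (1).

Suppose that $k=\Fpbar$.
Choose a model $X_0$ of $X$ over a finite field so large that $\Pic(X_0)\to S_X$ is surjective.
Then $X_0$ and $X$ have the same numerical data, and $\Aut(X_0)\subset\Aut(X)$.
So (3) follows from (1).
\qed

\subsection{Proof of Theorem~\ref{thm:bir}}
Let $k$ be finite.

\begin{lemma}\label{lem:transport}
Let $X$ and $Y$ be normal projective varieties of dimension $n$ over $k$,
and let $g\colon\Cl(X)\to\Cl(Y)$ be an isomorphism that preserves volumes.
Let $H$ be an ample Cartier divisor on $X$, and put $\delta(D):=D^{g^{-1}}\cdot H^{n-1}$ for $D\in\Cl(Y)$.
Then $(H^g,\delta)$ is a weak polarization of $Y$.
\end{lemma}
\begin{proof}
Property [P2] is clear, and [P3] is Lemma~\ref{lem:KT} on $X$.
Let $E$ be a prime divisor on $Y$, and put $E':=E^{g^{-1}}$.
For every integer $t\ge 0$ the class $H^g+tE$ is big, so $H+tE'$ is big.
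A big class has positive degree, and hence $\delta(E)\ge 0$.
If $\delta(E)=0$, then the classes $H+tE'$ all have the same degree.
By Corollary~\ref{cor:bigfinite}, two of them coincide, so $E$ is torsion in $\Cl(Y)$.
This is impossible on a projective variety. Hence [P1] holds.
\end{proof}

Let $H$ be very ample on $X$, and let $g\colon\Cl(X)\to\Cl(Y)$ be an isomorphism of divisorial data.
Then $H^g$ is birational, $\delta(H^g)=H^n$, and $\delta(K_Y)=K_X\cdot H^{n-1}$.
So Theorem~\ref{thm:bir}\,(2) follows from Lemma~\ref{lem:transport} and Theorem~\ref{thm:finite}.

A pseudo-automorphism that fixes the class of $H$
is the restriction of a linear transformation of the projective space in which $|H|$ embeds $X$.
Hence the kernel of $\PsAut(X)\to\Ow(X)$ is finite.
The rest of Theorem~\ref{thm:bir}\,(1) is the case $G=\Ow(X)$ of the following result.

\begin{theorem}\label{thm:criterion}
Let $X$ be a normal projective variety over a finite field.
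Let $G$ be a group of automorphisms of $\Cl(X)$ that fix $K_X$ and preserve volumes,
and let $G'\subset G$ be the subgroup of elements induced by pseudo-automorphisms.
Then $G'$ has finite index in $G$ if and only if
there is a class $D$ such that $D^g$ is birational for every $g\in G$.
\end{theorem}
\begin{proof}
Suppose that $G=g_1G'\cup\dots\cup g_lG'$, and let $H$ be ample.
The classes $H^{g_1},\dots,H^{g_l}$ are big,
so there is an integer $m$ such that all the $mH^{g_i}$ are birational.
Then $D:=mH$ has the required property.

Conversely, let $D$ be as in the statement.
Let $D_1,\dots,D_l$ generate $\Cl(X)$.
Choose a very ample divisor $H$ so positive that the classes $H\pm D_j$ and
$$
B:=H-K_X-(n+2)D
$$
are big. Let $g\in G$.
By Proposition~\ref{prop:frob}, applied with $L=D^g$ to the big class $B^g$,
the class $B^g+K_X+(n+1)D^g$ is effective.
Adding the birational class $D^g$, we find that $H^g$ is birational.
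By Lemma~\ref{lem:transport} and Theorem~\ref{thm:finite},
the pairs $(X,H^g)$ fall into finitely many equivalence classes.
In other words, the orbit $H^G$ is covered by finitely many orbits of the image $P$ of $\PsAut(X)$.

Let $\widetilde G$ be the group of all automorphisms of $\Cl(X)$ that preserve volumes.
The stabilizer $\widetilde G_H$ permutes the set of classes $D'$ such that $D'$ and $2H-D'$ are both big.
This set is finite by Corollary~\ref{cor:bigfinite},
and it generates $\Cl(X)$ because it contains $H$ and the $H+D_j$.
So $\widetilde G_H$ is finite.
As $G$ is covered by finitely many double cosets $\widetilde G_H\,g\,P$,
it is covered by finitely many cosets of $P$.
Therefore $G'=G\cap P$ has finite index in $G$.
\end{proof}

\section{An algorithm and applications}\label{sec:algo}
Let $X\subset\PP^N$ be a smooth projective variety over a finite field $k$, given by equations,
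and let $h\in S_X$ be the hyperplane class.
Suppose that divisors $D_1,\dots,D_\rho$ representing a basis of $S_X$ are also given.
The following procedures are exhaustive searches, and we make no claim about their efficiency.

\begin{algorithm}\label{algo:fiber}
The input is an element $g\in\OG(X)$, and the output is the list of the graphs of the elements of $\varphi_X^{-1}(g)$.

\step{1}. Put $d:=(h+h^g)^n$.
The graph of any element of $\varphi_X^{-1}(g)$ has degree $d$ in the Segre embedding of $X\times X$.

\step{2}. For each of the finitely many $k$-linear spaces of forms of degree $d$,
compute its reduced zero locus on $X\times X$,
and test by elimination whether this locus is the graph of an automorphism $f$.

\step{3}. Output those $f$ for which $f^*D_i\cdot D_j\cdot h^{n-2}=D_i^g\cdot D_j\cdot h^{n-2}$ for all $i$ and $j$.
By the Hodge index theorem, these equalities are equivalent to $\varphi_X(f)=g$.
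\end{algorithm}

\begin{algorithm}\label{algo:main}
The input is a finite generating set $\Sigma=\Sigma^{-1}$ of a subgroup $G\subset\OG(X)$.
The output is a finite set $\varGamma$ of automorphisms of $X$ and a finite subset $\D$ of $G$.

\step{0}. Put $\D:=\{1\}$ and $\varGamma:=\varphi_X^{-1}(1)$.

\step{1}. Take a pair $(g,s)\in\D\times\Sigma$ that has not yet been treated.
By Algorithm~\ref{algo:fiber}, search for $g'\in\D$ and $f\in\Aut(X)$ with $gs=\varphi_X(f)\,g'$.
If they exist, add $f$ to $\varGamma$. Otherwise add $gs$ to $\D$.

\step{2}. Repeat Step 1 until every pair has been treated.
\end{algorithm}

\begin{proposition}
Algorithm~\ref{algo:main} stops after finitely many steps.
The set $\varGamma$ generates $\varphi_X^{-1}(G)$, and $|\D|$ is the index of $G\cap\Image\varphi_X$ in $G$.
In particular, if $\Sigma$ generates $\OG(X)$, then $\varGamma$ generates $\Aut(X)$.
\end{proposition}
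\begin{proof}
The elements of $\D$ lie in distinct right cosets of $G\cap\Image\varphi_X$,
and by Theorem~\ref{thm:main} there are finitely many such cosets.
At the end, the set of cosets represented in $\D$ is stable under $\Sigma$, so it contains every coset.
By Schreier's lemma, $\varphi_X(\varGamma)$ generates $G\cap\Image\varphi_X$.
Moreover, $\varGamma$ contains $\Ker\varphi_X$.
\end{proof}

In the following corollaries, $X$ is any normal projective variety over a finite field.

\begin{corollary}\label{cor:arith}
Suppose that every $x\in\Nef(X)$ with $x^n>0$ is ample.
Let $\mathbf G$ be the algebraic group over $\Q$ of linear transformations of $S_X\otimes\Q$
that preserve the forms $x^n$ and $K_X\cdot x^{n-1}$.
Then $\Image\varphi_X$ has finite index in $\mathbf G(\Z)$, and $\Aut(X)$ is finitely presented.
\end{corollary}
\begin{proof}
The ample cone is connected, and it is open and closed in the semi-algebraic set $\{x\mid x^n>0\}$.
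This set has finitely many connected components, which are permuted by $\mathbf G(\Z)$.
So $\OG(X)$ has finite index in $\mathbf G(\Z)$.
Arithmetic groups are finitely presented~\cite[Theorem 4.2]{PR},
and we conclude by Theorem~\ref{thm:main}.
\end{proof}

Let $\Nef^+(X)$ be the convex hull of $\Nef(X)\cap(S_X\otimes\Q)$.
The existence of a fundamental domain on this cone, the other problem treated in~\cite{Shimada},
depends only on the numerical data.

\begin{corollary}
The group $\Image\varphi_X$ has a rational polyhedral fundamental domain on $\Nef^+(X)$
if and only if $\OG(X)$ has one.
In this case $\Aut(X)$ is finitely presented.
\end{corollary}
\begin{proof}
By Looijenga~\cite[Section 4]{Looijenga},
a subgroup of $\OG(X)$ has such a fundamental domain if and only if
the translates of some rational polyhedral cone in $\Nef^+(X)$ cover the ample cone,
and the subgroup is then finitely presented.
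This covering property passes to larger groups.
It also passes to subgroups of finite index, on replacing the cone by the convex hull of finitely many translates.
Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Two counterexamples}\label{sec:examples}
\subsection{Other ground fields}
The classical example of nine points on a plane cubic shows that the ground field matters in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:sharp}
Let $k$ be an algebraically closed field that is not algebraic over a finite field.
Then there is a smooth projective surface $X$ over $k$
such that $\OG(X)$ is infinite and $\Image\varphi_X$ is finite.
\end{proposition}
\begin{proof}
Let $C\subset\PP^2$ be a smooth cubic.
The group $\Pic^0(C)$ has infinite rank~\cite{FJ}.
So we can choose nine points on $C$ whose classes, together with the class of a line section,
are linearly independent in $\Pic(C)$.
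Let $X$ be the blow-up of these points, and identify $C$ with its strict transform.
Then $C\in|-K_X|$, $C^2=0$, and the restriction map $\Pic(X)\to\Pic(C)$ is injective.
Hence every irreducible curve $\Gamma\ne C$ meets $C$,
and by adjunction $\Gamma^2\ge\Gamma\cdot C-2\ge -1$.

Let $e\in S_X$ satisfy $e^2=K_X\cdot e=-1$.
The class $K_X-e$ has negative degree on the nef curve $C$, so $e$ is effective by Riemann--Roch.
Since $e\cdot C=1$, we have $e=\Gamma+mC$ with $\Gamma$ irreducible and $m\ge 0$.
Then $\Gamma^2=-1-2m$, so $m=0$.
Thus these classes $e$ are exactly the classes of the irreducible curves of negative square,
and $\Nef(X)$ is the part of the closed positive cone on which they are all non-negative.
It follows that every isometry of $S_X$ fixing $K_X$ belongs to $\OG(X)$.
In particular, $\OG(X)$ contains the affine Weyl group of type $E_8$, which is infinite.

On the other hand, $\Aut(X)$ preserves $C$, the only irreducible curve orthogonal to $K_X$.
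It acts on $\Pic^0(C)$, and hence on the subgroup $K_X^\perp$, through a finite group.
An isometry that is trivial on $K_X^\perp$ sends each $x$ to $x+aK_X$ for some $a\in\Q$ with $a\,(K_X\cdot x)=0$,
so it is the identity.
Hence $\Image\varphi_X$ is finite.
\end{proof}

\subsection{The set of birational classes}
Datum (iii) cannot be omitted from Theorem~\ref{thm:bir}\,(2),
even if the volume function is replaced by the function $h^0$.

\begin{example}
Let $n\ge 4$, let $d\ge 2$ be prime to $p$, and put
$$
Y_d:=\Proj\, k[x_0,\dots,x_n,y]/(x_0^d+\dots+x_n^d),\qquad \deg x_i=1,\quad \deg y=d.
$$
This is a normal projective cone over the Fermat hypersurface of degree $d$ in $\PP^n$.
By the Grothendieck--Lefschetz theorem, $\Cl(Y_d)$ is generated by $\OOO(1)$.
The canonical class is $\OOO(-n-1)$, and
$$
\sum_{m\ge 0}h^0(Y_d,\OOO(m))\,t^m=\frac{1-t^d}{(1-t)^{n+1}(1-t^d)}=\frac{1}{(1-t)^{n+1}}.
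$$
So $Y_d$ has the same class group, canonical class and function $h^0$ as $\PP^n$.
But $\OOO(m)$ is birational on $Y_d$ exactly when $m\ge d$.
Hence no two of the varieties $Y_d$ are related by a small birational map.
\end{example}

\begin{remark}
We do not know whether (iii) can be omitted from Theorem~\ref{thm:bir}\,(1);
that is, whether the condition in Theorem~\ref{thm:criterion} always holds.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BMS} S. Brandhorst, G. Martin and T. Schnieders,
\emph{The cone conjecture for Enriques surfaces in any characteristic}, arXiv:2604.05827.

\bibitem{BLvL} M. Bright, A. Logan and R. van Luijk,
\emph{Finiteness theorems for $K3$ surfaces over arbitrary fields}, arXiv:1810.04905.

\bibitem{CD} S. Cantat and I. Dolgachev,
\emph{Rational surfaces with a large group of automorphisms}, J. Amer. Math. Soc. \textbf{25} (2012), 863--905.

\bibitem{DOYZ} T.-C. Dinh, K. Oguiso, X. Yu and Q. Zhou,
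\emph{A rational surface with discrete and non-finitely generated automorphism group}, arXiv:2609.40045.

\bibitem{FJ} G. Frey and M. Jarden,
\emph{Approximation theory and the rank of abelian varieties over large algebraic fields},
Proc. London Math. Soc. \textbf{28} (1974), 112--128.

\bibitem{FKL} M. Fulger, J. Koll\'ar and B. Lehmann,
\emph{Volume and Hilbert function of $\R$-divisors}, Michigan Math. J. \textbf{65} (2016), 371--387.

\bibitem{HMX} C. Hacon, J. McKernan and C. Xu,
\emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013), 1077--1111.

\bibitem{Harbourne} B. Harbourne,
\emph{Blowings-up of $\PP^2$ and their blowings-down}, Duke Math. J. \textbf{52} (1985), 129--148.

\bibitem{Kahn} B. Kahn,
\emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France \textbf{134} (2006), 395--415.

\bibitem{Keeler} D. Keeler,
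\emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. \textbf{130} (2008), 1327--1336.

\bibitem{Kollar85} J. Koll\'ar,
\emph{Toward moduli of singular varieties}, Compositio Math. \textbf{56} (1985), 369--398.

\bibitem{KM} J. Koll\'ar and T. Matsusaka,
\emph{Riemann--Roch type inequalities}, Amer. J. Math. \textbf{105} (1983), 229--252.

\bibitem{KollarMori} J. Koll\'ar and S. Mori,
\emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{LM} R. Lazarsfeld and M. Musta\c{t}\u{a},
\emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem{Lesieutre} J. Lesieutre,
\emph{A projective variety with discrete, non-finitely generated automorphism group},
Invent. Math. \textbf{212} (2018), 189--211.

\bibitem{LieblichMaulik} M. Lieblich and D. Maulik,
\emph{A note on the cone conjecture for $K3$ surfaces in positive characteristic}, arXiv:1102.3377.

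\bibitem{Looijenga} E. Looijenga,
\emph{Discrete automorphism groups of convex cones of finite type}, Compos. Math. \textbf{150} (2014), 1939--1962.

\bibitem{Matsusaka} T. Matsusaka,
\emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem{MM} T. Matsusaka and D. Mumford,
\emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem{MS} M. Musta\c{t}\u{a} and K. Schwede,
\emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem{Oguiso} K. Oguiso,
\emph{A surface in odd characteristic with discrete and non-finitely generated automorphism group}, arXiv:1901.01351.

\bibitem{PSS} I. Piatetski-Shapiro and I. Shafarevich,
\emph{A Torelli theorem for algebraic surfaces of type $K3$}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 530--572.

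\bibitem{PR} V. Platonov and A. Rapinchuk,
\emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Shimada} I. Shimada,
\emph{An algorithm to compute automorphism groups of $K3$ surfaces and an application to singular $K3$ surfaces},
Int. Math. Res. Not. (2015), 11961--12014; arXiv:1304.7427.

\bibitem{Sterk} H. Sterk,
\emph{Finiteness results for algebraic $K3$ surfaces}, Math. Z. \textbf{189} (1985), 507--513.

\bibitem{Tate} J. Tate,
\emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.

\end{thebibliography}

\end{document}
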